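# Extension of the Ricci flow under pointwise time integrals of the Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** F. He proved that a closed Ricci flow extends past time $T$ if $F(x)=\int_0^T|\mathrm{Ric}|(x,t)\,dt$ is continuous. In every dimension we replace continuity by a local, one-sided condition that allows small jumps. In dimension four we replace it by boundedness. In dimensions at least eight we show that boundedness is not enough: we construct a singular Ricci flow on $S^8$ with bounded $F$, uniformly equivalent metrics and bounded scalar curvature.

## 1. Introduction

Let $g(t)$, $0\le t<T<\infty$, be a Ricci flow on a closed manifold $M^n$. Let $\lambda_+$ be the positive part of the largest Ricci eigenvalue, and put
$$F(x)=\int_0^T|\mathrm{Ric}|(x,t)\,dt,\qquad F_+(x)=\int_0^T\lambda_+(x,t)\,dt\le F(x).$$
Call $x$ *regular* if $|\mathrm{Rm}|$ is bounded on $U\times[0,T)$ for some neighbourhood $U$ of $x$. By Hamilton's theorem [H1], the flow extends past $T$ exactly when every point is regular.

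**Known results.** The flow extends if $\mathrm{Ric}$ is bounded (Šešum [Se]), if $\int_0^T\sup_M|\mathrm{Ric}|\,dt<\infty$ (Wang [W]), and more generally if $F$ is finite and continuous (He [He]). I know of no earlier weakening of He's continuity hypothesis.

On the related scalar curvature problem, two 2026 preprints of OpenAI show the following.

- Bounded scalar curvature implies extension when $n=4$ [O1].
- It does not on $S^2\times S^{q+1}$ for a sufficiently large, unspecified $q\ge10$ [O2]. This uses flows of Stolarski [St], in which a 2-sphere shrinks to a point. In particular those metrics are not uniformly equivalent and $F$ is unbounded.

Neither result is used below.

**New results.**

**Theorem A.** *There is $\varepsilon_n>0$ with the following property. Let $\Theta$ be either $F$ or $F_+$. A point $x$ is regular if and only if*
$$\Theta(x)<\infty\quad\text{and}\quad\limsup_{y\to x}\Theta(y)<\Theta(x)+\varepsilon_n .$$
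*In particular, the flow extends if this holds at every point.*

This contains He's theorem, and is a short application of pseudolocality. In dimension four no smallness is needed.

**Theorem B.** *Let $n\le4$. If $g(t)\ge c\,g(0)$ on $U\times[0,T)$ for an open set $U$ and some $c>0$, then every point of $U$ is regular. In particular, the flow extends past $T$ whenever $F_+$ is bounded.*

The last assertion follows from $g(t)\ge\exp(-2F_+)g(0)$. No upper bound on scalar curvature is assumed. Theorem B is false in high dimensions, even if such a bound is added.

**Theorem C.** *For every integer $j\ge6$ there are a Ricci flow $g(t)$, $0\le t<T<\infty$, on $S^8$ and a constant $C$ such that:*

1. $C^{-1}(T-t)^{-3j/4}\le\max|\mathrm{Rm}|(\cdot,t)\le C(T-t)^{-3j/4}$;
2. *$F\le C$, and $F$ is continuous except at one point;*
3. $C^{-1}g(0)\le g(t)\le Cg(0)$;
4. $|R|\le C$.

*Products with flat tori give singular flows with bounded $F$ and properties 1, 3 and 4 in every dimension $n\ge8$.*

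Thus for $n\ge8$ the constant $\varepsilon_n$ cannot be taken arbitrarily large, and uniform equivalence of the metrics does not imply extension. Theorem C also brings the counterexample to the scalar curvature conjecture down to dimension eight. I do not settle dimensions 5, 6 and 7.

The matched ansatz behind Theorem C follows Velázquez [V] and Stolarski [St]. The strategy of comparing first $|\mathrm{Ric}|$ and then $R$ with barriers also appears in [O2]. The new ingredients are a Ricci-flat model diffeomorphic to $\mathbb R^8$ and a sharp stability inequality for it.

## 2. Proof of Theorem A

We use Perelman's pseudolocality theorem [P, Theorem 10.1] in the following form. There are $\delta_P,\epsilon_P>0$, depending only on $n$, with this property. Suppose a closed Ricci flow exists on $[0,(\epsilon_Pr)^2]$. Suppose that at time $0$ the ball $B(y,r)$ has $R\ge-r^{-2}$ and satisfies the Euclidean isoperimetric inequality up to a factor $1-\delta_P$. Then $|\mathrm{Rm}|(y,t)\le t^{-1}+(\epsilon_Pr)^{-2}$.

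Near a regular point $\Theta$ is finite and continuous, by dominated convergence. Conversely, suppose $\Theta(x)<\infty$ and $\Theta<\Theta(x)+\varepsilon$ near $x$. Let $\lambda\ge\lambda_+$ be the integrand of $\Theta$. By the maximum principle, $R\ge-C_0$ for some $C_0>0$.

Choose $t_0$ with $\int_{t_0}^T\lambda(x,t)\,dt<\varepsilon$ and $C_0(T-t_0)<\varepsilon$. Since $\int_0^{t_0}\lambda\,dt$ is continuous, $\int_{t_0}^T\lambda\,dt<3\varepsilon$ on a neighbourhood $U$ of $x$. All Ricci eigenvalues lie in $[-(n-1)\lambda_+-C_0,\lambda_+]$. After shrinking $U$, there is therefore a chart in which
$$\exp(-7n\varepsilon)\,g_{\rm Eucl}\le g(t)\le\exp(7n\varepsilon)\,g_{\rm Eucl}\qquad\text{on }U\times[t_0,T).$$

Take $\varepsilon=\varepsilon_n$ small. Then there are $r_0>0$ and a neighbourhood $U'$ of $x$ such that every ball $B_{g(t_1)}(y,r)$ with $y\in U'$, $r\le r_0$ and $t_1\ge t_0$ satisfies the hypotheses of pseudolocality. Fix $t_1\ge t_0$ with $T-t_1\le(\epsilon_Pr_0)^2$. Taking $r=\sqrt{t-t_1}/\epsilon_P$ gives $|\mathrm{Rm}|\le2/(t-t_1)$ on $U'\times(t_1,T)$. So $x$ is regular. ∎

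## 3. Proof of Theorem B

We use Bamler's theorem [B, Theorems 2.5, 2.40, 2.46], in the form given in [BCDMZ, Theorem 1.2].

> Let $(N^4,h(t))$, $t\le0$, be a non-flat blow-up limit of a closed Ricci flow at a finite time. It has a tangent flow at infinity, a limit of $\lambda_ih(t/\lambda_i)$ with $\lambda_i\to0$. This is the self-similar flow of a complete shrinking gradient soliton on an orbifold with isolated singularities. The flows converge smoothly away from the orbifold points. Either $R>0$ everywhere on the soliton, or it is $\mathbb R^4/\Gamma$ with $\Gamma\ne1$.

Taking a product with a flat torus, we may assume $n=4$. Since $R\ge-C_0$, the volume form is bounded above. The lower bound on $g(t)$ therefore implies an upper bound on $U$.

Suppose a point of $U$ is not regular. Take a coordinate ball $\{|x|\le1\}\subset U$ centred there. On it $C^{-1}g_{\rm Eucl}\le g(t)\le Cg_{\rm Eucl}$.

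Let $(x_i,t_i)$ maximize $(1-|x|)^2|\mathrm{Rm}|$ over $t\le T-1/i$. These maxima tend to infinity. With $Q_i=|\mathrm{Rm}|(x_i,t_i)$, we have $|\mathrm{Rm}|\le4Q_i$ for $|x-x_i|\le(1-|x_i|)/2$ and $t\le t_i$. Uniform equivalence gives noncollapsing. By Hamilton's compactness theorem [H2], the flows rescaled by $Q_i$ subconverge to a complete non-flat ancient flow $(N,h(t))$.

The metrics $h(t)$ are uniformly equivalent to one another. The maps $\sqrt{Q_i}(x-x_i)$ subconverge to an embedding $\psi:N\to\mathbb R^4$ that is bi-Lipschitz for every $h(t)$, with a constant independent of $t$.

Take a tangent flow at infinity, with soliton potential $f$. Equivalence of the volume forms gives
$$\Big|\int_{s_1}^{s_2}R(x,t)\,dt\Big|\le C\qquad\text{for all }x\text{ and }s_1<s_2<0 \tag{3.1}$$
on $N$. This bound is scale invariant. It passes to the regular part of the tangent flow, and by continuity to the orbifold points.

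The potential has a critical point $p$. Indeed, $\nabla f$ vanishes at any isolated orbifold point, and if there is none then $f$ attains its minimum by [CZ, Theorem 1.1]. At $p$ we have $R(p,t)=R(p,-1)/|t|$, so (3.1) forces $R(p,-1)=0$. Hence the tangent flow is $\mathbb R^4/\Gamma$ with $\Gamma\neq1$.

Thus an exhaustion of $(\mathbb R^4\setminus0)/\Gamma$ by annuli has embeddings $\iota_i$ into $(N,\lambda_ih(-1/\lambda_i))$, with pulled-back metrics converging to the flat one. Let $|p|\ge|p'|>0$. A path from $\iota_i(p)$ to $\iota_i(p')$ either stays in $\iota_i(B(p,|p|/2))$ or leaves it. So its length is at least
$$(1-o(1))\min\{d(p,p'),|p|/2\}\ge(1-o(1))\,d(p,p')/4 .$$
After translations, the maps $\sqrt{\lambda_i}\,\psi\circ\iota_i$ therefore subconverge to a bi-Lipschitz embedding, which extends to $\psi_\infty:\mathbb R^4/\Gamma\to\mathbb R^4$.

The image of the punctured cone is closed in $\mathbb R^4\setminus\{\psi_\infty(0)\}$. It is open by invariance of domain. So the punctured cone is homeomorphic to $\mathbb R^4\setminus0$, which is simply connected. This contradicts $\Gamma\ne1$. ∎

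## 4. A stable Ricci-flat metric on $\mathbb R^8$

### 4.1 Invariant tensors

From now on all tensors are invariant under the action of $Sp(2)Sp(1)$ on $\mathbb H^2=\mathbb R^8$, and $r=|x|$. Split the unit round metric of $S^7$ as $g_V+g_H$ along the Hopf fibration $S^3\to S^7\to S^4$.

The radial, vertical and horizontal spaces are inequivalent irreducible isotropy representations. So an invariant symmetric 2-tensor $h$ has eigenvalues $(h_0,h_1,h_2)$ on them, with $|h|^2=h_0^2+3h_1^2+4h_2^2$. At a fixed point of the action, $h$ is a multiple of the metric.

Write an invariant metric as $g=ds^2+a^2g_V+b^2g_H$. With $'=d/ds$, put $A=a'/a$, $B=b'/b$ and $H=3A+4B$. The submersion and Gauss equations give the Ricci eigenvalues
$$-H'-3A^2-4B^2,\qquad \frac2{a^2}+\frac{4a^2}{b^4}-A'-HA,\qquad\frac{12}{b^2}-\frac{6a^2}{b^4}-B'-HB, \tag{4.1}$$
and the mixed sectional curvatures
$$K_{01}=-A'-A^2,\qquad K_{02}=-B'-B^2,\qquad K_{12}=a^2b^{-4}-AB.$$

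Let $\Delta_L$ be the Lichnerowicz Laplacian, and let $h'$ have eigenvalues $h_i'$. Then $|\nabla h|^2=|h'|^2+\mathcal N_g(h)$ and $\langle\Delta_Lh-\Delta h,h\rangle=\mathcal C_g(h)$, where
$$\begin{aligned}\mathcal N_g(h)&=6A^2(h_0-h_1)^2+8B^2(h_0-h_2)^2+24a^2b^{-4}(h_1-h_2)^2,\\ \mathcal C_g(h)&=-6K_{01}(h_0-h_1)^2-8K_{02}(h_0-h_2)^2-24K_{12}(h_1-h_2)^2 .\end{aligned}$$
Integration by parts shows that $h\mapsto\Delta_Lh-h''-Hh'$ is the symmetric endomorphism with quadratic form $\mathcal Q_g=\mathcal C_g-\mathcal N_g$. Explicitly,
$$\mathcal Q_g(h)=6A'(h_0-h_1)^2+8B'(h_0-h_2)^2+24(AB-2a^2b^{-4})(h_1-h_2)^2. \tag{4.2}$$
Let $\Lambda_g=\max_{|h|=1}\mathcal Q_g(h)$, and set $\Lambda_g=0$ at fixed points. Then $0\le\Lambda_g\le C|\mathrm{Rm}|$. Kato's inequality gives
$$\langle\Delta_Lh,h\rangle\le|h|\,(\Delta+\Lambda_g)|h|\qquad\text{wherever }h\ne0. \tag{4.3}$$

Set $\gamma=8/3$. By (4.1), the cone
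$$g_C=dr^2+r^2\big(\tfrac9{25}g_V+\tfrac95g_H\big)$$
over Jensen's squashed sphere is Ricci-flat. It is not flat, since $K_{12}\neq0$.

Let $\kappa_{-\gamma},\kappa_0,\kappa_2$ have $g_C$-eigenvalues $(0,\frac47,-\frac37)$, $(1,1,1)$ and $(7,-1,-1)$. They diagonalize (4.2), and $\kappa_\nu$ has eigenvalue $-\nu(\nu+6)r^{-2}$. Hence, for $v=v(r,t)$,
$$(\partial_t-\Delta_L^{g_C})(v\,r^\nu\kappa_\nu)=\Big(v_t-v_{rr}-\frac{7+2\nu}{r}v_r\Big)r^\nu\kappa_\nu . \tag{4.4}$$
Write $\kappa=\kappa_{-\gamma}$. Every radial multiple of $\kappa$ is trace-free and divergence-free.

### 4.2 The model

Asymptotically conical Ricci-flat metrics with this symmetry are known; see Chi [C]. We give the construction because we need the precise estimates below.

**Proposition 4.1.** *There is a smooth invariant Ricci-flat metric $g_N$ on $\mathbb R^8$ with*
$$g_N=g_C+r^{-\gamma}\kappa+O(r^{-3})\qquad(r\to\infty), \tag{4.5}$$
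*together with the corresponding derivative estimates. The function $\Lambda=\Lambda_{g_N}$ vanishes near the origin. For $r>0$ we have $\Delta r\ge c/r$ and*
$$(\Delta+\Lambda)r^{-\beta}\le-c\big(\beta(6-\beta)-\tfrac{80}9\big)r^{-\beta-2}\le0\qquad(\gamma\le\beta\le3). \tag{4.6}$$

*Proof.* **A planar system.** Put
$$P=1+8z-2z^2,\quad G=\frac{2(1-z)(5z-1)}P,\quad e=1-2y^2,\quad m=1+12y^2 .$$
With a dot denoting $d/d\log r$, consider
$$\dot z=-14yz,\qquad\dot y=e\,(G-6y).$$
On $[\frac15,1]$ we have
$$0\le G\le\tfrac13,\qquad zG_z=\frac{28z(1-2z)(1+z)}{P^2}\le\frac{40}{63}.$$
The bound $G\le\frac13$ reduces to $(2z-1)^2\ge0$. The last bound is an equality at $z=\frac15$. It follows because $z/P^2$ and $(1-2z)(1+z)$ decrease on $[\frac15,\frac12]$, while $G_z\le0$ on $[\frac12,1]$.

The equilibrium $(z,y)=(1,0)$ has eigenvalues $2$ and $-8$. Follow the unstable branch with $y>0$, on which initially $G\sim8y$. Since $G\le\frac13$, it satisfies $y\le\frac1{18}$, and so $e\ge\frac{161}{162}$, as long as it lies in the region
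$$\tfrac15<z<1,\qquad0<y<G/3 .$$
It never leaves this region. The corners are equilibria, $\dot y>0$ on the lower boundary, and on the upper boundary
$$\big(y-G/3\big)^{\displaystyle\cdot}=G\big(-e+\tfrac{14}9zG_z\big)\le G\big(-\tfrac{161}{162}+\tfrac{80}{81}\big)<0 .$$

Since $z$ decreases, the branch converges to $(\frac15,0)$, where the eigenvalues are $-\frac83$ and $-\frac{10}3$. Thus $\xi=\log5z$ satisfies $\xi=c_1r^{-\gamma}+O(r^{-3})$, and $y=O(r^{-\gamma})$. Moreover
$$\dot\xi\ge-\tfrac{14}3G\ge-\tfrac{80}{27}\xi .$$
As $\frac{80}{27}<3$, this forces $c_1>0$. Rescale $r$ so that $c_1=1$.

**The metric.** Define
$$a=c_*rz^{2/7},\qquad b=c_*rz^{-3/14},\qquad u=\frac1b\sqrt{\frac P{7ez}},\qquad ds=\frac{dr}{ru},$$
where $c_*^2=\frac9{25}5^{4/7}$. Then $ru$ is bounded between positive constants and tends to $1$ at infinity.

The identity $zP_z/P=\frac47+\frac27G$ gives $u'=-mu^2$. Put $\theta=eG-7y$. Using $m+6e=7$, we get
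$$A=u(1-4y),\quad B=u(1+3y),\quad H=7u,\quad A'=-u^2(m+4\theta),\quad B'=-u^2(m-3\theta).$$
Consequently $H'=-7mu^2=-3A^2-4B^2$, and
$$A'+HA=u^2e(6-4G)=\frac{2/z+4z}{b^2},\qquad B'+HB=u^2e(6+3G)=\frac{12-6z}{b^2}.$$
Since $z=a^2/b^2$, the metric is Ricci-flat by (4.1). The expansion of $\xi$ and $(\log ru)^{\displaystyle\cdot}=-12y^2$ give (4.5).

On the analytic unstable curve the flow is analytically linearizable, so $z$ and $y$ are analytic in $r^2$ near $0$. The metric is then a combination of the polynomial tensors $g_{\rm Eucl}$, $r^2dr^2$ and $r^4g_V$, with coefficients analytic in $r^2$. It is therefore smooth at the origin, where it equals $c_*^2g_{\rm Eucl}$.

**Stability.** In (4.2) the coefficient of $h_0^2$ is $-14mu^2<0$. Maximize over $h_0$ and use $(h_1-h_2)^2\le\frac7{12}|h|^2$. This gives $\Lambda\le u^2\max(J,0)$, where
$$J=12-192y^2-e\Big(\frac{196z^2}P+2G\Big)+\frac{24\theta^2}m .$$
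At the origin $J=-16$, so $\Lambda=0$ nearby.

We have $\theta\le G\le\frac13$. Since $3y\le G$, we also have
$$-\theta\le(\tfrac73-e)G\le1.34\,G,\qquad-\theta\le(7-3e)y\le0.224 .$$
Hence $\theta^2\le G/3$ for either sign of $\theta$. Next,
$$\frac{196z^2}P=\frac{28}9+\frac{14(1+13z)}{9(1-z)}G\ge\frac{28}9+7G .$$
Since $9e\ge8$ and $m\ge1$, these bounds give $J\le\frac{80}9-185y^2$, and the right side is positive. Finally,
$$\Delta r^p=p\,u^2(p+6-12y^2)\,r^p .$$
Taking $p=-\beta$ and $p=1$ completes the proof. ∎

For $\gamma\le\beta\le3$ we smooth $r^{-\beta}$ inside the ball where $\Lambda=0$. The flux $-a^3b^4(r^{-\beta})'$ is positive and has positive derivative. Modify it inside that ball, keeping both properties, so that it equals $sa^3b^4$ near the origin $s=0$.

Integrating gives a smooth positive function $\Phi_\beta$, equal to $r^{-\beta}$ for large $r$, with
$$(\Delta+\Lambda)\Phi_\gamma\le0,\qquad(\Delta+\Lambda)\Phi_\beta\le-c_\beta(1+r)^{-\beta-2}\quad(\gamma<\beta\le3). \tag{4.7}$$

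For $\ell>0$, let $g_\ell$ have Cartesian coefficients $(g_N)_{ik}(x/\ell)$. It is isometric to $\ell^2g_N$. Put $\hat r=r+\ell$.

**Lemma 4.2.** *If $g$ is invariant and $\sum_{i\le2}\hat r^i|\partial^i(g-g_\ell)|\le\varepsilon$ at a point, with $\varepsilon$ small, then $\Lambda_g\le\Lambda_{g_\ell}+C\varepsilon\hat r^{-2}$ there.*

*Proof.* For $g_\ell$, the quantities $A$, $B$ and $a/b^2$ are comparable to $1/r$. They change by $O(\varepsilon/r)$ on passing to $g$. So $\mathcal N_g\ge(1-C\varepsilon)\mathcal N_{g_\ell}$ as forms in $(h_0,h_1,h_2)$. Also $\mathcal C_{g_\ell}=O(\hat r^{-2})$ and $\mathcal C_g-\mathcal C_{g_\ell}=O(\varepsilon\hat r^{-2})$. Hence $\mathcal Q_g\le(1-C\varepsilon)\mathcal Q_{g_\ell}+C'\varepsilon\hat r^{-2}|h|^2$. ∎

## 5. Construction of the singular flow

### 5.1 Parameters and norms

Fix $j\ge6$, and put $\delta=1/(4j)$ and $\beta=(1+\delta)\gamma<3$. Let $L$ be a large parameter. Until $L$ is fixed in §6, constants are independent of $L$, and $o(1)$ tends to zero uniformly in space and time as $L\to\infty$.

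Realize $S^8$ as the ball $\{r\le3L\}$, with centre $o$, together with a second ball carrying the same linear action. Extend $g_C$ and $r$ smoothly and invariantly over the second ball, with $3L\le r\le4L$ there. Do this once for $L=1$ and then rescale.

For $t\in[-1,0)$ set $\tau=-t$ and
$$\eta^\gamma=L^{\gamma-2j},\quad\ell=\eta\tau^{j/\gamma},\quad\epsilon=\ell/\sqrt\tau\le\eta=o(1),\quad r_*=\epsilon^{1/2}\sqrt\tau=\epsilon^{-1/2}\ell,$$
$$q=r^2+\tau,\qquad\rho=\min(\hat r,1),\qquad\omega=(q/\tau)^j(\ell/\hat r)^\gamma,\qquad W=\omega^{1+\delta}.$$
Then
$$\omega\asymp(\ell/\hat r)^\gamma\quad(r\le\sqrt\tau),\qquad\omega\asymp(r/L)^{2j-\gamma}\quad(r\ge\sqrt\tau).$$
In particular $\omega\le C$ everywhere, and $\omega=o(1)$ for $r_*/2\le r\le3\sqrt L$.

At each $(x,t)$ take the backward parabolic cylinder of radius $\rho(x,t)/10$, intersected with $\{t\ge-1\}$. Use Cartesian coordinates, or uniformly regular charts on the second ball. On such a cylinder $\rho$, $q$ and $W$ vary by bounded factors.

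Fix $\alpha\in(0,1)$. Let $|k|_{2+\alpha}$ and $|f|_\alpha$ be the parabolic Hölder norms of the component functions, after the cylinder is rescaled to unit size. Define Banach spaces of invariant symmetric 2-tensors by
$$\|k\|_{\mathcal X}=\sup W^{-1}|k|_{2+\alpha},\qquad\|f\|_{\mathcal Y}=\sup\rho^2W^{-1}|f|_\alpha .$$

### 5.2 The approximate solution

Let $p=\sum_{i=0}^jp_ir^{2i}\tau^{j-i}$, where $p_0=1$ and
$$(2i+2)(2i+\tfrac83)\,p_{i+1}=-(j-i)p_i .$$
By (4.4), the tensor $h=\eta^\gamma p\,r^{-\gamma}\kappa$ solves $\partial_th=\Delta_L^{g_C}h$. Being trace-free and divergence-free, it solves the linearized Ricci flow.

Fix a cutoff $0\le\chi\le1$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Set
$$\bar g=\chi(r/r_*)\,g_\ell+\big(1-\chi(r/r_*)\big)\big(g_C+\chi(r/\sqrt L)\,h\big).$$
For large $L$ this is a smooth metric, with uniformly controlled coefficients on the rescaled cylinders. It satisfies
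$$\mathrm{Rm}(\bar g)=O(\hat r^{-2}),\qquad\partial_t\bar g=O(\omega/q),\qquad\bar g-g_C=O(\omega)\ \text{ for }r\ge r_*. \tag{5.1}$$
Here and in the next proof the estimates can be differentiated. A spatial derivative costs a factor $\hat r^{-1}$, and a time derivative costs $q^{-1}\le C\hat r^{-2}$.

On $\{r\le1\}$, the difference $\bar g-g_\ell$ vanishes for $r\le r_*$. Elsewhere in that set it is $O(\omega)$, along with its scaled spatial derivatives.

**Lemma 5.1.** *The error $E=-2\mathrm{Ric}(\bar g)-\partial_t\bar g$ satisfies $\|E\|_{\mathcal Y}=o(1)$.*

*Proof.* We treat four regions.

- For $r\le2r_*$ we have $\partial_t\bar g=O(\epsilon\,\omega\hat r^{-2})$. For $r\asymp r_*$, (4.5) gives
$$g_C+h-g_\ell=O\big(\omega\,[\,r^2/\tau+(\ell/r)^{1/3}]\big)=O(\epsilon^{1/6}\omega).$$
So $E=O(\epsilon^{1/6}\omega\hat r^{-2})$ for $r\le2r_*$, while $\omega^{-\delta}\le C\epsilon^{-\gamma\delta/2}\le C\epsilon^{-1/18}$.
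- For $2r_*\le r\le\sqrt L$ the linear terms cancel. So $E=O(\omega^2r^{-2})$, and $\omega^{1-\delta}=o(1)$.
- For $\sqrt L\le r\le2\sqrt L$ we have $\rho=1$, $E=O(\omega/L)$ and $\omega^{-\delta}\le CL^{1/4}$.
- For $2\sqrt L\le r\le3L$ we have $E=0$. On the second ball, $E=O(L^{-2})$ and $W\asymp1$. ∎

### 5.3 The linear equation

**Proposition 5.2.** *For large $L$, the operator $\mathcal P=\partial_t-\Delta_L^{\bar g}:\mathcal X\to\mathcal Y$ has a right inverse $S$ with $\|S\|\le C$.*

No initial condition is imposed. This freedom is what permits the prescribed decay as $t\to0$. We first prove a scalar lemma.

**Lemma 5.3.** *Let $d>2$ and $\vartheta>0$, and let $\mu>0$ be a non-integer. Let $f$ be continuous on $\{r>0,\ t<0\}$, supported in $\{\vartheta\sqrt\tau/2\le r\le2\}$, with $|f|\le q^{\mu-1}$. Then*
$$v_t-v_{rr}-\tfrac{d-1}rv_r=f$$
*has a distributional solution, depending linearly on $f$, with $|v|\le C\min(q^\mu,q^{\lfloor\mu\rfloor})$.*

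*Proof.* Put $N=\lfloor\mu\rfloor$. First suppose $|f|\le1$ and $f$ is supported in $\frac12\le r\le2$, $\tau\le C$. Let $v$ be the forward Duhamel solution given by the Bessel heat kernel
$$\frac{(r\tilde r)^{1-d/2}}{2s}\exp\Big(-\frac{r^2+\tilde r^2}{4s}\Big)I_{d/2-1}\Big(\frac{r\tilde r}{2s}\Big)\,\tilde r^{d-1}d\tilde r ,$$
where $s$ is the elapsed time. This is a probability kernel, so $|v|\le C$.

For $r\le\frac14$ and $\frac12\le\tilde r\le2$, the kernel is smooth in $(r^2,s)$ and vanishes to infinite order at $s=0$. So near $(0,0)$, the function $v$ is smooth in $(r^2,t)$, with uniform bounds, and solves the homogeneous equation.

In these variables the operator lowers polynomial degree by exactly one. Hence the degree $N$ Taylor polynomial $\pi$ of $v$ at $(0,0)$ also solves the homogeneous equation. Thus $v-\pi$ is a solution, and $|v-\pi|\le C\min(q^{N+1},q^N)$.

In general, use a fixed partition of unity to split $f$ into pieces supported in $2^{-i-1}\le r\le2^{-i+1}$, $i\ge-1$. Apply the special case to each piece after parabolic rescaling, and sum. The result is bounded by
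$$C\sum_{i\ge-1}4^{-i\mu}\min\big((4^iq)^{N+1},(4^iq)^N\big)\le C\min(q^\mu,q^N),$$
because $N<\mu<N+1$. ∎

*Proof of Proposition 5.2.* Let $\|f\|_{\mathcal Y}\le1$.

**Step 1: a damped equation.** Put
$$w=(q/\tau)^{j(1+\delta)}\Phi_\beta(r/\ell)\asymp W,\qquad\mathcal H=\partial_t-\Delta_{\bar g}-\Lambda_{\bar g}-|\partial_t\bar g| .$$
On $r\le\sqrt\tau$, the time derivative, the derivatives of the first factor of $w$, and $|\partial_t\bar g|$ contribute $O(w/\tau)$ to $\mathcal Hw$. So (4.7) and Lemma 4.2 give
$$\mathcal Hw\ge\big((c-o(1))\hat r^{-2}-C/\tau\big)w\qquad(r\le\sqrt\tau).$$
Fix $\vartheta\in(0,1)$ so small that, for large $L$, $\mathcal Hw\ge\frac c2\hat r^{-2}w$ on $r\le\vartheta\sqrt\tau$.

For $r\ge\vartheta\sqrt\tau$ we have $w=\eta^\beta q^{j(1+\delta)}r^{-\beta}$. Hence $\mathcal Hw\ge-(K-1)r^{-2}w$ there, for some constant $K>1$. Define
$$V=Kr^{-2}\Big(1-\chi\Big(\frac{2r}{\vartheta\sqrt\tau}\Big)\Big)\chi(r).$$
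Then, on all of $S^8\times[-1,0)$,
$$(\mathcal H+V)\big(\exp(K(t+1))\,w\big)\ge c\rho^{-2}W .$$

Solve $(\mathcal P+V)k_1=f$ with $k_1(-1)=0$. The solution is invariant, by uniqueness. By (4.3), $(\mathcal H+V)|k_1|\le|f|$ wherever $k_1\ne0$. The maximum principle gives $|k_1|\le CW$. Schauder estimates on the rescaled cylinders then give $\|k_1\|_{\mathcal X}\le C$.

**Step 2: removing the damping.** The tensor $Vk_1$ is supported in $\vartheta\sqrt\tau/2\le r\le2$. Extend it by zero to $t<-1$; it remains Hölder continuous. Write $Vk_1=\sum_\nu f_\nu r^\nu\kappa_\nu$. Then
$$|f_\nu|\le C\eta^\beta q^{\mu_\nu-1},\qquad2\mu_\nu=(2j-\gamma)(1+\delta)-\nu .$$
With $\delta'=\delta(j-\frac43)\in(0,\frac14)$, the three exponents $\mu_\nu$ are
$$j+\delta',\qquad j-\tfrac43+\delta',\qquad j-\tfrac73+\delta' .$$
Each has fractional part at least $\delta'$.

By (4.4) and Lemma 5.3, there is $k_2$ on the punctured cone with $(\partial_t-\Delta_L^{g_C})k_2=Vk_1$. Together with interior Schauder estimates, the lemma gives
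$$|k_2|_{2+\alpha}\le CW\,(r/\sqrt q)^{\beta-\gamma}\min(1,q^{-\delta'})\qquad(\ell\le r\le L). \tag{5.2}$$

Let $\zeta=(1-\chi(r/r_*))\chi(r/\sqrt L)$, which equals $1$ on the support of $V$. Put $S_0f=k_1+\zeta k_2$. Then $S_0$ is linear, $\|S_0\|\le C$, and
$$\mathcal PS_0f-f=[\mathcal P,\zeta]k_2+\zeta\,(\Delta_L^{g_C}-\Delta_L^{\bar g})k_2 .$$
The first term is supported where $r\asymp r_*$ or $r\asymp\sqrt L$. There the right side of (5.2) is $o(1)W$. The second term is $o(1)$ in $\mathcal Y$ by (5.1), since $\omega=o(1)$ on the support of $\zeta$.

So $\|\mathcal PS_0-I\|=o(1)$, and we take $S=S_0(\mathcal PS_0)^{-1}$. ∎

### 5.4 The nonlinear equation

For $g=\bar g+k$, let $X^l=g^{ab}\big(\Gamma(g)^l_{ab}-\Gamma(\bar g)^l_{ab}\big)$. The Ricci–DeTurck equation
$$\partial_tg=-2\mathrm{Ric}(g)+\mathcal L_Xg \tag{5.3}$$
is equivalent to $\mathcal Pk=E+Q(k)$. Here $Q(k)$ is a sum of terms $k*\bar\nabla^2k$, $\bar\nabla k*\bar\nabla k$ and $\mathrm{Rm}(\bar g)*k*k$, with coefficients smooth in small $k$.

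Since $W\le C$, on a fixed small ball of $\mathcal X$ we have
$$\|Q(k)-Q(\tilde k)\|_{\mathcal Y}\le C(\|k\|_{\mathcal X}+\|\tilde k\|_{\mathcal X})\|k-\tilde k\|_{\mathcal X}.$$
By Lemma 5.1 and the contraction principle, the map $k\mapsto S(E+Q(k))$ has a fixed point with $\|k\|_{\mathcal X}=o(1)$.

The resulting invariant solution $g$ of (5.3) is smooth for $t>-1$. For $t\ge-\frac12$, interior regularity bounds all its derivatives uniformly on the rescaled cylinders.

On $r\le1$ it is $o(1)$-close to $g_\ell$ in the scaled $C^2$ norm, and $g_N$ is not flat. Therefore
$$|\mathrm{Rm}(g)|\le C\rho^{-2},\qquad\max|\mathrm{Rm}(g(t))|\asymp\ell^{-2}=\eta^{-2}\tau^{-3j/4}. \tag{5.4}$$

## 6. Proof of Theorem C

### 6.1 The Ricci curvature

Let $U=|\mathrm{Ric}(g)|_g$. We claim that, for large $L$,
$$U\le C_L\big(1+\tau^{-1}(\ell/\hat r)^\gamma\big)\qquad(t\ge-\tfrac12). \tag{6.1}$$

From $2\mathrm{Ric}(\bar g)=-E-\partial_t\bar g$ and $\|k\|_{\mathcal X}=o(1)$ we first get
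$$U\le C\omega/q+o(1)W\rho^{-2}. \tag{6.2}$$
Along Ricci flow, $\partial_t\mathrm{Ric}=\Delta_L\mathrm{Ric}$. So (4.3) gives $\mathcal H_1U\le0$ wherever $U>0$, where $\mathcal H_1$ is the linear operator
$$\mathcal H_1=\partial_t-\Delta_g-X\cdot\nabla-\Lambda_g-2U .$$

Let $\Psi=(\Phi_\gamma+\Phi_3)(r/\ell)\asymp(\ell/\hat r)^\gamma$. On $D=\{K_1r^2\le\tau/2\}$, consider
$$Z=\tau^{-1}(1-K_1r^2/\tau)\Psi .$$
There $|\partial_tZ|\le C\tau^{-2}\Psi$, with $C$ independent of $K_1$. Fix $K_1\ge\max(C,1)$. By (4.7),
$$(\partial_t-\Delta_{g_\ell}-\Lambda_{g_\ell})Z\ge\frac c{\tau\hat r^2}\Big(\frac\ell{\hat r}\Big)^3+\frac{K_1}{\tau^2}\Big(\Psi\Delta r^2+2\langle\nabla r^2,\nabla\Psi\rangle-\Psi\Big), \tag{6.3}$$
where the last bracket is computed with $g_\ell$.

As $r/\ell\to\infty$, that bracket divided by $\Psi$ tends to $16-4\gamma-1>0$. So the last term can be negative only where $r\le C\ell$. There it is $O(\tau^{-2})$, whereas the first term is at least $c\epsilon^{-2}\tau^{-2}$.

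On $D$, each of the quantities
$$\sum_{i\le2}\hat r^i|\partial^i(g-g_\ell)|,\qquad\hat r|X|,\qquad\hat r^2U$$
is at most $o(1)(\ell/\hat r)^{1/3}$. For the first two, use $\|k\|_{\mathcal X}=o(1)$ and the bounds on $\bar g-g_\ell$ in §5.2. For the third, use (6.2) and $\omega\hat r^2/\tau\asymp\epsilon^2(\ell/\hat r)^{2/3}$.

Since $\gamma+\frac13=3$, Lemma 4.2 shows that replacing the operator in (6.3) by $\mathcal H_1$ loses only $o(1)$ times the first term on the right. Hence $\mathcal H_1Z>0$ on $D$ for large $L$.

On the lateral boundary of $D$, (6.2) gives $U\le CZ$. At $t=-\frac12$, compactness gives $U\le C_LZ$. The maximum principle for $U/Z$ now gives $U\le C_LZ$ on $D$ for $t\ge-\frac12$. Outside $D$, the right side of (6.2) is bounded. This proves (6.1).

### 6.2 The scalar curvature

Proposition 4.1 and the smallness of $g-g_\ell$ and $\hat r|X|$ give, for large $L$,
$$(\Delta_g+X\cdot\nabla)r\ge c/r\qquad(0<r\le1).$$
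Now fix $L$. From here on constants may depend on it.

Since $j/\gamma\ge2$, we have $\ell\le\tau^2$, so (6.1) gives $U^2\le C/r$. Also $(\partial_t-\Delta_g-X\cdot\nabla)R=2U^2$. For large $C'$, the function $R+C'r$ is therefore a strict subsolution on $0<r\le1$.

It has no spatial maximum at $o$, because $R$ is smooth and $r=|x|$. It is bounded at $t=-\frac12$ and on $\{r\ge1\}$. So $R$ is bounded above. The maximum principle also bounds $R$ below, and thus
$$|R|\le C. \tag{6.4}$$

### 6.3 The time integral

At $o$, symmetry gives $\mathrm{Ric}=\frac R8g$. Hence $U(o,t)\le C$.

The Ricci tensor satisfies the linear system $\partial_t\mathrm{Ric}=\Delta_L\mathrm{Ric}+\mathcal L_X\mathrm{Ric}$. Interior estimates at scale $\ell$, together with (6.1), give $|\nabla\mathrm{Ric}|\le C/(\tau\ell)$ for $r\le\ell$ and $t\ge-\frac14$. Integrating from $o$ when $r\le\ell$, and using (6.1) when $r\ge\ell$, we obtain
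$$U\le C+\frac C\tau\min\Big(\frac r\ell,\frac\ell r\Big). \tag{6.5}$$

Let $\phi_t$ be the flow of $-X$, with $\phi_{-1/4}=\mathrm{id}$. It is equivariant and fixes $o$. The metrics $\tilde g(t)=\phi_t^*g(t)$ form a smooth Ricci flow on $[-\frac14,0)$.

For $x\ne o$, let $\Omega_x$ be the region containing $o$ and bounded by the orbit of $x$. If $x$ is the opposite pole, let $\Omega_x=S^8$. Then $\mathrm{vol}_{g(t)}\Omega_x\asymp r(x)^8$ and $\phi_t(\Omega_x)=\Omega_{\phi_t(x)}$. By (6.4), the $\tilde g(t)$-volume of a fixed set changes by a bounded factor. Therefore
$$r(\phi_t(x))\asymp r(x)\qquad\text{uniformly in }x\text{ and }t. \tag{6.6}$$

So (6.5) also holds for $\tilde g$. Since $d\tau/\tau=(\gamma/j)\,d\ell/\ell$, for $x\ne o$ we get
$$\int_{-1/4}^0|\mathrm{Ric}(\tilde g)|(x,t)\,dt\le C+C\int_0^\infty\min\Big(\frac{r(x)}\ell,\frac\ell{r(x)}\Big)\frac{d\ell}\ell=3C .$$
At $o$ the integrand itself is bounded. Thus $F$ is bounded, which implies property 3.

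Properties 1 and 4 are (5.4) and (6.4). By (5.4) and (6.6), every point other than $o$ is regular, so $F$ is continuous there. The flow is singular, so by Theorem A, $F$ is discontinuous at $o$. This gives property 2. Translating time by $\frac14$ completes the proof. ∎
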